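\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\gl}{\lambda}
\newcommand{\gep}{\varepsilon}
\newcommand{\gO}{\Omega}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bP}{\mathbf P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\ind}{\mathbf 1}
\newcommand{\lint}{\llbracket}
\newcommand{\rint}{\rrbracket}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}^{N,k}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erf}{erf}

\title[Cutoff of SEP with arbitrary conductances]{Cutoff of the simple exclusion process with arbitrary conductances}
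\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the mixing time of the simple exclusion process with $k\le N/2$ particles on $N$ sites. On the segment, assuming only that the resistances obey a law of large numbers and that $k\to\infty$, we prove cutoff at time $(1+o(1))(2\pi^2)^{-1}N^2\log k$, with a window of order $N^2$ and an explicit Gaussian profile. For arbitrary conductances on the segment and arbitrary $k$, we show that cutoff is equivalent to the product condition. At positive density this equivalence holds on every finite network, and a one-particle quantity gives the mixing time up to a multiple of the relaxation time. In particular, there is cutoff on all vertex-transitive networks. We also prove Oliveira's conjecture that exclusion mixes, up to a universal constant, at least as fast as independent walks. The main tool is an inequality which bounds all correlations of a strongly Rayleigh measure by its covariances.
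\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
In the simple exclusion process, each edge of a finite graph exchanges the contents of its endpoints at a rate called its conductance. The spectral gap $\gl$ of this process equals that of a single particle \cite{CLR}. The mixing time is harder to determine, since the total variation distance involves correlations of all orders. We show that, for any conductances, the correlations of order one and two suffice.

\subsection{The simple exclusion process on the segment}
For unit conductances on $N$ sites, Wilson \cite{Wil} found the mixing time up to a factor $2$, and Lacoin \cite{LacSeg} proved cutoff at $(2\pi^2)^{-1}N^2\log k$. Yang \cite{Yang} extended this to conductances whose inverses $r(x,x+1)$ satisfy the law of large numbers \eqref{LLN} below, under three more hypotheses:
\begin{equation}\label{extra}
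\max_x r(x,x+1)\le Ce^{(\log N)^{\upsilon}},\qquad \min_x r(x,x+1)\gg\frac1{\log N},\qquad k\ge cN^{\varrho},
\end{equation}
for some $\upsilon<1$ and $\varrho>0$. Tang and Yang \cite{TY} removed the first two when $k/N$ has a positive limit, as a consequence of cutoff for the interchange process. These works give the first order of the mixing time.

We remove all of \eqref{extra} and obtain the window and the profile. The result also holds on the circle, which answers a question in \cite[Section 1.2]{Yang}. We then drop \eqref{LLN} as well, and characterize cutoff on the segment for all conductances and all $k$.

\subsection{A short review of related results}
\subsubsection{Cutoff on other graphs}
Gaussian profiles were obtained by Lacoin \cite{LacCirc} on the homogeneous circle and by Chen \cite{Chen26} on tori; see also the earlier preprint \cite{Chen21} on graphs approximating a limit space. Hermon, Kozma and Salez \cite{HKS} proved cutoff at $(2\gl)^{-1}\log N$ when $k=N^{1-o(1)}$ and the return probabilities of one particle are $O(1/N)$ at all times of order $1/\gl$. They leave expanders and the hypercube open. Theorem \ref{th:network} covers these graphs, and all others. It is the conservative counterpart of a theorem of Salez \cite{Sal} on exclusion with reservoirs, whose use of negative dependence to bound an $L^2$ distance inspired our approach.

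\subsubsection{General upper bounds}
Oliveira \cite{Oli} bounded the mixing time by $C\log N$ times that of one particle, and conjectured that it is at most a constant times that of $k$ independent particles. Hermon and Pymar \cite{HP} confirmed this for several classes of regular graphs. Alon \cite{Alon} proved the bound $C\gl^{-1}\log N$ on all networks. We use the eigenvalue estimate of \cite{HKS,Alon}, recalled as Lemma \ref{lem:gap}.

\section{Model and results}

\subsection{Model}
A \emph{network} is a set $V$ of $N\ge2$ sites with symmetric conductances $c(x,y)\ge0$ whose support is a connected graph. We identify $\xi\in\{0,1\}^V$ with a subset of $V$, and write $\gO_j$ for the set of configurations with $j$ particles. The simple exclusion process on $\gO_j$ has generator
\[
(\cL_jF)(\xi):=\sum_{\{x,y\}}c(x,y)\left[F(\xi\circ\tau_{x,y})-F(\xi)\right],
\]
where $\tau_{x,y}$ is the transposition of $x$ and $y$. We set $P^{(j)}_t:=e^{t\cL_j}$. For one particle we write $P_t$ for the semigroup, $p_t(x,y)$ for its kernel and $\gl$ for its spectral gap. Norms and scalar products refer to the counting measure, $\|\cdot\|$ is the $\ell^2$ norm, and $\bar\phi$ is the average of $\phi\in\bbR^V$.

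By particle-hole symmetry we always take $1\le k\le N/2$, and we put $\rho:=k/N$. Let $\mu$ be the uniform measure on $\gO_k$. We write $\nu_t$ for the law at time $t$ when the initial law is $\nu$, and $\nu^\xi_t$ when $\nu=\delta_\xi$. Define
\[
d_{N,k}(t):=\max_{\xi\in\gO_k}\|\nu_t^\xi-\mu\|_{\TV},\qquad \tmix(\gep):=\inf\{t\ge0:\ d_{N,k}(t)\le\gep\}.
\]
In asymptotic statements, the network and $k$ depend on $N\to\infty$. There is \emph{cutoff} if $\tmix(\gep)/\tmix(1-\gep)\to1$ for every $\gep\in(0,1)$. Since $\tmix(\gep)\ge\gl^{-1}\log\frac1{2\gep}$, cutoff requires the \emph{product condition}
\begin{equation}\label{PC}
\lim_{N\to\infty}\gl\,\tmix(1/4)=\infty.
\end{equation}

\subsection{Results in dimension one}
The segment is $V=\lint1,N\rint:=\{1,\dots,N\}$ with edges $\{x,x+1\}$, $x<N$. The circle has the additional edge $\{N,N+1\}$, where $N+1\equiv1$. With $r(x,x+1):=1/c(x,x+1)$, consider the condition
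\begin{equation}\label{LLN}
\lim_{N\to\infty}\frac1N\max_m\Big|\sum_{x=1}^m r(x,x+1)-m\Big|=0,
\end{equation}
where $m$ runs up to the number of edges. Let $\erf(z):=\frac2{\sqrt\pi}\int_0^ze^{-v^2}dv$.

\begin{theorem}\label{th:LLN}
Assume \eqref{LLN} and $k\to\infty$, on the segment or on the circle. For every $s\in\bbR$,
\begin{equation}\label{profileLLN}
d_{N,k}\Big(\frac{\log k}{2\gl}+\frac s\gl\Big)=\erf\Big(\frac{\sin(\pi\rho)}{2\pi\rho\sqrt{1-\rho}}\,e^{-s}\Big)+o(1).
\end{equation}
Moreover, $N^2\gl\to\pi^2$ on the segment and $N^2\gl\to4\pi^2$ on the circle. In particular, on the segment $\tmix(\gep)\sim(2\pi^2)^{-1}N^2\log k$ for all $\gep\in(0,1)$, with a window of order $N^2$.
\end{theorem}

\begin{theorem}\label{th:segment}
For each $\gep\in(0,1/2)$ there is $C_\gep$ such that, for all $N$, all $k$ and all positive conductances on the segment,
\[
\tmix(\gep)-\tmix(1-\gep)\le\frac{C_\gep}{\gl}\sqrt{1+\gl\,\tmix(1-\gep)}.
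\]
Hence cutoff on the segment is equivalent to \eqref{PC}.
\end{theorem}

The case $k=1$ is contained in the theorem of Ding, Lubetzky and Peres \cite{DLP} on birth-and-death chains.

\subsection{Results on general networks}
We introduce the one-particle time
\[
t_*:=\inf\left\{t\ge0:\ \|P_t\phi-\bar\phi\|\le1\text{ for all }\phi\in[-1,1]^V\right\}.
\]

\begin{theorem}\label{th:network}
There is a universal constant $C$ such that, for every network, every $k$ and every $\gep\in(0,1/2]$,
\begin{equation}\label{eq:network}
t_*-\frac C\gl\log\frac N{k\gep}\le\tmix(1-\gep)\le\tmix(\gep)\le t_*+\frac C\gl\log\frac N{k\gep}.
\end{equation}
One always has $t_*\le(2\gl)^{-1}\log N$. If the network is vertex-transitive, then also $t_*\ge(2\gl)^{-1}\log(2N/\pi)$.
\end{theorem}

Thus, when $\liminf k/N>0$, cutoff is equivalent to \eqref{PC} and its window is $O(1/\gl)$. On vertex-transitive networks there is cutoff at $(2\gl)^{-1}\log N$ whenever $k=N^{1-o(1)}$.

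\begin{theorem}\label{th:oliveira}
Let $t_{\mathrm{ind}}$ be the $1/4$-mixing time of $k$ independent labelled walks with generator $\cL_1$. There is a universal constant $C$ such that $\tmix(1/4)\le C\,t_{\mathrm{ind}}$ for every network and every $k$.
\end{theorem}

Theorem \ref{th:LLN} will follow from a general statement about profiles. Set
\[
\sigma:=\sqrt{\rho(1-\rho)},\qquad \Delta(t):=\sigma^{-1}\max_{\xi\in\gO_k}\|P_t\xi-\rho\|.
\]

\begin{theorem}\label{th:profile}
Assume that $k\to\infty$ and that, for some constant $K$,
\begin{equation}\label{U}
\max_{x\in V}p_{1/\gl}(x,x)\le K/N.
\end{equation}
Then
\[
\lim_{N\to\infty}\ \sup_{t\ge0}\big|d_{N,k}(t)-\erf\big(\Delta(t)/\sqrt8\big)\big|=0.
\]
Moreover, $C_K^{-1}\le k^{-1/2}e^{\gl t}\Delta(t)\le C_K$ for $t\ge1/\gl$, so that $\tmix(\gep)=(2\gl)^{-1}\log k+O(1/\gl)$.
\end{theorem}

\begin{rem}
The hypothesis $k\to\infty$ in Theorems \ref{th:LLN} and \ref{th:profile} is necessary: for bounded $k$, \eqref{U} and Theorem \ref{th:oliveira} show that \eqref{PC} fails. On general networks, some restriction on $k$ is needed for \eqref{PC} to imply cutoff, by Pak's example for $k=1$ (see \cite[Chapter 18]{LP}). We do not determine the first order of the mixing time on a general network when $k\le N^{1-c}$.
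\end{rem}

\subsection*{Organization}
Section \ref{sec:prelim} collects the known tools. Sections \ref{sec:lower} and \ref{sec:upper} bound the distance to equilibrium from below and from above by one- and two-point functions, and prove Theorems \ref{th:network} and \ref{th:oliveira}. Section \ref{sec:segment} proves Theorem \ref{th:segment}, and Section \ref{sec:profile} proves Theorems \ref{th:profile} and \ref{th:LLN}. Appendix \ref{app:two} bounds the two-point function near time $t_*$, and Appendix \ref{app:gap} recalls the proof of Lemma \ref{lem:gap}. Unless stated otherwise, $C$ denotes a universal constant which may change from line to line.

\section{Preliminaries}\label{sec:prelim}

\subsection{Correlation functions}
For $\phi\in\bbR^V$, define $\phi^{[j]}\in\bbR^{\gO_j}$ by $\phi^{[j]}(S):=\prod_{x\in S}\phi(x)$. If $\eta$ has law $\nu$ on $\{0,1\}^V$, we set
\[
u(x):=\nu[\eta(x)],\qquad f:=u-\rho,\qquad W:=u^{[2]}-\nu\big[\eta^{[2]}\big],\qquad M_j:=\nu\big[(\eta-\rho)^{[j]}\big],
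\]
adding a superscript $\nu$ when needed. A function on $\gO_2$, such as $W$, is also viewed as a symmetric matrix with zero diagonal, but its norms are always sums over unordered pairs.

The map $\eta\mapsto(\eta-\rho)^{[j]}$ commutes with permutations of $V$. This gives the usual duality relation
\begin{equation}\label{dual}
M_j^{\nu_t}=P_t^{(j)}M_j^\nu.
\end{equation}
For the same reason, the operator $\partial:\bbR^{\gO_j}\to\bbR^{\gO_{j-1}}$ given by $\partial a(A):=\sum_{x\notin A}a(A\cup\{x\})$ satisfies $\partial P_t^{(j)}=P^{(j-1)}_t\partial$. Let
\[
Q_t[\phi]:=(P_t\phi)^{[2]}-P_t^{(2)}\phi^{[2]}.
\]
If $\nu$ is a product measure, for instance a Dirac mass, then $W^{\nu_t}=Q_t[f^\nu]$ by \eqref{dual}. The next lemma is a form of Liggett's comparison with independent particles \cite[Chapter VIII]{Lig}.

\begin{lemma}\label{lem:Q}
Each entry of $Q_t[\phi]$ is a nonnegative quadratic form in $\phi$. Moreover,
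\begin{gather}
Q_{s+t}[\phi]=P_t^{(2)}Q_s[\phi]+Q_t[P_s\phi],\label{Q1}\\
\sum_yQ_t[\phi](x,y)\le P_t(\phi^2)(x),\qquad \|Q_t[\phi]\|_1\le\tfrac12\|\phi\|^2,\qquad\|Q_t[\phi]\|\le\|\phi\|_\infty\|\phi\|,\label{Q2}\\
P_s^{(2)}Q_t[\phi]\le2\,(P_{s+t}|\phi|)^{[2]},\label{Q3}\\
P_t^{(2)}(\{x,y\},\cdot)\le\big(p_t(x,\cdot)+p_t(y,\cdot)\big)^{[2]}.\label{Q4}
\end{gather}
\end{lemma}

\begin{proof}
A direct computation gives $(\frac{d}{ds}-\cL_2)(P_s\phi)^{[2]}=\Gamma_s$, where $\Gamma_s(x,y):=c(x,y)(P_s\phi(x)-P_s\phi(y))^2$. Hence $Q_t[\phi]=\int_0^tP^{(2)}_{t-s}\Gamma_s\,ds$, which proves the first claim. In particular $P_t^{(2)}\phi^{[2]}\le(P_t\phi)^{[2]}$. Applied to $\ind_{\{x,y\}}$, this is \eqref{Q4}. Applied to $|\phi|$ and then to $P_t|\phi|$, it gives \eqref{Q3}. The identity \eqref{Q1} is immediate. Finally, $\partial\phi^{[2]}=N\bar\phi\,\phi-\phi^2$, so that $\partial Q_t[\phi]=P_t(\phi^2)-(P_t\phi)^2$. This yields the first bound in \eqref{Q2}, and the other two follow from it.
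\end{proof}

\subsection{Strongly Rayleigh measures}
A law $\nu$ on $\{0,1\}^V$ is \emph{strongly Rayleigh} (SR) if $\nu[\prod_xz_x^{\eta(x)}]\ne0$ whenever all the $z_x$ have positive imaginary part. We use the following results of Borcea, Br\"and\'en and Liggett \cite{BBL}. Product measures are SR. The class of SR measures is closed under limits, under taking marginals, under conditioning on the value of a coordinate, and under the exclusion dynamics. Every SR measure satisfies $W\ge0$. In particular $\nu_t^\xi$ and $\mu$ are SR. For an SR measure on $\gO_k$ we have
\begin{equation}\label{Wrow}
0\le W(x,y)\le u(x)u(y),\qquad\sum_yW(x,y)=u(x)(1-u(x)).
\end{equation}

Given such a measure $\nu$, consider the chain which removes a uniformly chosen particle $X$ from $\eta$ and then adds a particle, with probability proportional to the $\nu$-weight of the result. Its spectral gap is at least $1/k$ by \cite[Theorem 1.1]{ALOV}, which applies because homogeneous SR measures are strongly log-concave. Its Dirichlet form at $F$ is the expected conditional variance of $F(\eta)$ given $\eta\setminus\{X\}$. Therefore, for every $F:\{0,1\}^V\to\bbR$,
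\begin{equation}\label{ES}
\Var_\nu(F)\le\nu\Big[\sum_{x\in\eta}\big(F(\eta)-F(\eta\setminus\{x\})\big)^2\Big].
\end{equation}
In particular, $\Var_\nu\langle a,\eta\rangle\le\sum_xa(x)^2u(x)$.

For $\nu$ on $\gO_k$, let $G:=\{x:u(x)\le2\rho\}$. Let $f_G$ and $W_G$ be the restrictions of $f$ and $W$ to sites and pairs inside $G$, extended by zero. Our bounds involve the three quantities
\[
\beta(\nu):=\sum_{x\notin G}u(x),\qquad D(\nu):=\frac{\|f\|^2+\|W\|}\rho,\qquad\widehat D(\nu):=\frac{\|f_G\|^2+\|W_G\|}\rho.
\]

\subsection{Harmonic decomposition}
For $1\le j\le k$, let $\cH_j\subset\bbR^{\gO_j}$ be the kernel of $\partial$ and let $\pi_j$ be the orthogonal projection onto it. It commutes with $P_t^{(j)}$. For $a\in\bbR^{\gO_j}$, put $F_a(\eta):=\langle a,(\eta-\rho)^{[j]}\rangle$; when $a\in\cH_j$, this equals $\langle a,\eta^{[j]}\rangle$.

We recall some classical facts (see \cite{FM}, and \cite[Section 2.4]{HKS}). The nonzero eigenvalues of $\partial^*\partial$ on $\bbR^{\gO_j}$ are $(j-i)(N-j-i+1)$, $0\le i<j$. The space $L^2(\mu)$ is the orthogonal sum of the constants and of the spaces $\{F_a:a\in\cH_j\}$, $1\le j\le k$. For $a\in\cH_j$,
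\[
\mu[F_a^2]=\kappa_j\|a\|^2,\qquad\kappa_j:=\frac{(k)_j(N-k)_j}{(N)_{2j}},
\]
where $(n)_j:=n(n-1)\cdots(n-j+1)$. Since $(n)_j\ge(n/e)^j$, we have $\kappa_j\ge(\rho/15)^j$. As $\nu[F_a]=\langle a,M_j\rangle$, the density of any $\nu$ on $\gO_k$ decomposes as
\begin{equation}\label{decomp}
\frac{d\nu}{d\mu}=1+\sum_{j=1}^kh_j,\qquad h_j=\kappa_j^{-1}F_{\pi_jM_j},\qquad\mu[h_j^2]=\kappa_j^{-1}\|\pi_jM_j\|^2.
\end{equation}

\begin{lemma}[\cite{HKS,Alon}]\label{lem:gap}
The smallest eigenvalue $\gamma_j$ of $-\cL_j$ on $\cH_j$ satisfies, for every $T>0$,
\begin{equation}\label{gapT}
T\gamma_j\ge j(1-e^{-\gl T})-\max_{S\in\gO_j}\sum_{x,y\in S}p_T(x,y).
\end{equation}
In particular, $\gamma_j\ge j\gl/10$.
\end{lemma}

\section{The lower bound on the mixing time}\label{sec:lower}

This section shows that an SR measure is almost singular with respect to $\mu$ as soon as $\beta$ or $\widehat D$ is large.

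\begin{proposition}\label{prop:lower}
Let $\nu$ be an SR measure on $\gO_k$ and let $q:=1-\|\nu-\mu\|_{\TV}$. Then
\[
\sum_x\frac{f(x)^2}{u(x)+\rho}\le\frac4q\qquad\text{and}\qquad\beta(\nu)+\widehat D(\nu)\le\frac Cq.
\]
\end{proposition}

\subsection{Proof of Proposition \ref{prop:lower}}
We use distinguishing statistics, as in \cite{Wil}. Chebyshev's inequality at the midpoint of the two means gives, for every $F$,
\begin{equation}\label{cheb}
(\nu[F]-\mu[F])^2\le4q^{-1}\big(\Var_\nu(F)+\Var_\mu(F)\big).
\end{equation}
Let $\Sigma:=\sum_xf(x)^2/(u(x)+\rho)$ and $F:=\langle f/(u+\rho),\eta\rangle$. The means differ by $\Sigma$, and the variances sum to at most $\Sigma$ by \eqref{ES}. Hence $\Sigma\le4/q$. It follows that $\beta\le6\Sigma\le24/q$ and $\|f_G\|^2\le3\rho\Sigma\le12\rho/q$.

Next, put $a:=W_G$ and
\[
F:=\langle a,(\eta-u)^{[2]}\rangle,\qquad L_x:=\sum_ya(x,y)(\eta(y)-u(y)).
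\]
Then $\nu[F]=-\|a\|^2$, while
\[
|\mu[F]|=\Big|\Big\langle a,f_G^{[2]}-\frac{\rho(1-\rho)}{N-1}\Big\rangle\Big|\le\|a\|\big(\|f_G\|^2+\rho\big)\le\frac{13\rho\|a\|}q.
\]
Let $\nu'$ be either $\nu$ or $\mu$, with one- and two-point functions $u'$ and $W'$. By \eqref{ES},
\[
\Var_{\nu'}(F)\le\sum_xu'(x)\,\nu'[L_x^2\mid\eta(x)=1].
\]
Given $\eta(x)=1$, the law is SR with means $u'(y)-W'(x,y)/u'(x)\le u'(y)$ for $y\neq x$. The conditional variance of $L_x$ is thus at most $\sum_ya(x,y)^2u'(y)$. By Cauchy--Schwarz and \eqref{Wrow}, the same quantity bounds $\big(\sum_ya(x,y)W'(x,y)/u'(x)\big)^2$. Therefore
\[
\nu'[L_x^2\mid\eta(x)=1]\le\sum_ya(x,y)^2\big(3u'(y)+2\|(u'-u)\ind_G\|^2\big).
\]
Since $u'\le2\rho$ on $G$, both variances are at most $C\rho^2\|a\|^2/q$. Now \eqref{cheb} gives $\|a\|^2\le C\rho\|a\|/q$, which concludes the proof.\qed

\subsection{The lower bound in Theorem \ref{th:network} and the estimates on $t_*$}
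For $\phi\in[-1,1]^V$, the function $\rho+\frac\rho2(\phi-\bar\phi)$ takes values in $[0,1]$ and has sum $k$. It therefore lies in the convex hull of $\gO_k$, and
\begin{equation}\label{hull}
\max_{\xi\in\gO_k}\|P_t\xi-\rho\|\ge\frac\rho2\|P_t\phi-\bar\phi\|.
\end{equation}
At $t=\tmix(1-\gep)$, the left side is at most $\sqrt{6/\gep}$ by Proposition \ref{prop:lower}. Since $P_s$ contracts functions of mean zero by $e^{-\gl s}$, we get $t_*\le t+\gl^{-1}\log(5/(\rho\sqrt\gep))$. This is the lower bound in \eqref{eq:network}.

The same contraction gives $t_*\le(2\gl)^{-1}\log N$. Conversely, if $\cL_1g=-\gl g$ with $g\ne0$ and $\phi=\operatorname{sign}g$, then
\begin{equation}\label{sign}
\|P_t\phi-\bar\phi\|\ge e^{-\gl t}\|g\|_1/\|g\|.
\end{equation}
On a vertex-transitive network, let $g$ be a standard Gaussian vector in this eigenspace, whose dimension we call $n$. Each coordinate has variance $n/N$. So $\|g\|_1$ has mean $\sqrt{2nN/\pi}$, while $\|g\|$ has mean at most $\sqrt n$. Some $g\neq0$ therefore satisfies $\|g\|_1\ge\sqrt{2N/\pi}\,\|g\|$, and $t_*\ge(2\gl)^{-1}\log(2N/\pi)$.

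\section{The upper bound on the mixing time}\label{sec:upper}

The main result of this section is a converse to Proposition \ref{prop:lower}.

\begin{proposition}\label{prop:upper}
For every network, every SR measure $\nu$ on $\gO_k$ and every $s\ge0$,
\begin{align}
\|\nu_s-\mu\|_{\TV}&\le C\sqrt{D(\nu)}\,e^{-\gl s/10},\label{up1}\\
\|\nu_s-\mu\|_{\TV}&\le2\beta(\nu)+C\sqrt{1+\widehat D(\nu)}\,e^{-\gl s/10}.\label{up2}
\end{align}
\end{proposition}

\subsection{A correlation inequality}
In this subsection $\nu$ is any SR measure on $\{0,1\}^V$. For $S\subset V$, let $m(S):=\nu[\prod_{x\in S}(\eta(x)-u(x))]$, and let $W_S$ be the principal submatrix of $W$ indexed by $S$.

\begin{lemma}\label{lem:per}
For every nonempty $S$ we have $m(S)^2\le e^{|S|}\per(W_S)$. Moreover, for distinct $x,y,z$,
\begin{equation}\label{three}
m(\{x,y,z\})^2\le4\,W(x,y)W(y,z)W(z,x).
\end{equation}
\end{lemma}

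\begin{proof}
Let $j:=|S|$. We may assume $j\ge2$, as $m$ vanishes on singletons. For $a\in(0,\infty)^S$, consider the real polynomial
\[
\Phi(\zeta):=\nu\Big[\prod_{x\in S}\big(\zeta+a_x(\eta(x)-u(x))\big)\Big].
\]
Suppose that $\operatorname{Im}\zeta<0$, and put $w_x:=\zeta/a_x-u(x)$. Then
\[
\Phi(\zeta)=\Big(\prod_{x\in S}a_xw_x\Big)\,\nu\Big[\prod_{x\in S}(1+1/w_x)^{\eta(x)}\Big]\neq0,
\]
because each $1+1/w_x$ has positive imaginary part. Hence all roots of $\Phi$ are real.

The three leading coefficients of $\Phi$ are $1$, $0$ and $-\frac12\langle a,W_Sa\rangle$. The squares of the roots thus sum to $\langle a,W_Sa\rangle$. Since $\Phi(0)=m(S)\prod_xa_x$, the inequality of arithmetic and geometric means gives
\begin{equation}\label{amgm}
m(S)^2\prod_{x\in S}a_x^2\le\big(\langle a,W_Sa\rangle/j\big)^j.
\end{equation}
Let $W'$ be obtained by adding $\delta>0$ to all entries of $W_S$, and let $a$ minimize $\frac12\langle a,W'a\rangle-\sum_x\log a_x$. Then the matrix $(a_xW'(x,y)a_y)_{x,y}$ is doubly stochastic, so the right side of \eqref{amgm} is at most $1$. By the theorem of Egorychev and Falikman \cite{Ego,Fal}, a doubly stochastic matrix of order $j$ has permanent at least $j!/j^j\ge e^{-j}$. Thus $1\le e^j\per(W')\prod_xa_x^2$, and $m(S)^2\le e^j\per(W')$. Letting $\delta\to0$ proves the first claim.

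For \eqref{three}, let $\omega:=W(x,y)W(y,z)W(z,x)$. If $\omega=0$, the first claim applies. Otherwise take $a_x=W(y,z)$, $a_y=W(z,x)$ and $a_z=W(x,y)$. Then $\Phi(\zeta)=\zeta^3-3\omega\zeta+\omega\,m(\{x,y,z\})$, and \eqref{three} says that its discriminant is nonnegative.
\end{proof}

\begin{lemma}\label{lem:M}
For all $j\ge1$ and all $w>0$ with $w\ge\|W\|$,
\begin{align}
\|M_j-f^{[j]}\|^2&\le2^j\sum_{i=2}^j(16\|W\|)^i\,\frac{\|f\|^{2(j-i)}}{(j-i)!},\label{M1}\\
\|M_j\|^2&\le(32w)^j\,e^{\|f\|^2/w}.\label{M2}
\end{align}
\end{lemma}

\begin{proof}
We first show that, for $i\ge1$,
\begin{equation}\label{msum}
\sum_{|S|=i}m(S)^2\le(16\|W\|)^i.
\end{equation}
By Lemma \ref{lem:per} we may assume $W\ne0$. Decomposing permutations into cycles and dropping the constraint that the cycles be disjoint, we find for $\theta>0$
\[
\sum_{S\subset V}\theta^{|S|}\per(W_S)\le\exp\Big(\sum_{\ell\ge2}\frac{\theta^\ell\tr(W^\ell)}\ell\Big).
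\]
Here $\tr(W^\ell)\le(\tr W^2)^{\ell/2}=(\sqrt2\|W\|)^\ell$. For $\theta=(2\sqrt2\|W\|)^{-1}$, the right side is at most $2$. Together with Lemma \ref{lem:per} and $4\sqrt2e<16$, this gives \eqref{msum}.

Now write $\eta-\rho=(\eta-u)+f$, so that $M_j(S)=\sum_{A\subset S}m(A)\prod_{x\in S\setminus A}f(x)$. The empty set contributes $f^{[j]}(S)$, and singletons contribute $0$. Cauchy--Schwarz, \eqref{msum} and the bound $\|f^{[i]}\|^2\le\|f\|^{2i}/i!$ yield \eqref{M1}. Keeping the term $A=\emptyset$ in the same computation yields \eqref{M2}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Let $h_j$ be the components of $d\nu_s/d\mu$, and let $f,W$ refer to $\nu$. By \eqref{decomp}, \eqref{dual}, Lemma \ref{lem:gap} and \eqref{M2},
\begin{equation}\label{hj}
\mu[h_j^2]\le\big(480\,w\rho^{-1}e^{-\gl s/5}\big)^j\,e^{\|f\|^2/w}\qquad\text{for all positive }w\ge\|W\|.
\end{equation}
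Take $w=\rho D(\nu)$. If $480D(\nu)e^{-\gl s/5}\le1/2$, then \eqref{up1} follows from $4\|\nu_s-\mu\|_{\TV}^2\le\sum_j\mu[h_j^2]$. Otherwise \eqref{up1} is trivial.

For \eqref{up2} we may assume $\beta:=\beta(\nu)\le1/2$. Let $\nu'$ be $\nu$ conditioned on having no particle outside $G$. It is SR, and $\|\nu_s-\nu'_s\|_{\TV}\le\|\nu-\nu'\|_{\TV}\le\beta$. By \eqref{up1}, it suffices to prove
\begin{equation}\label{Dcond}
D(\nu')\le2\widehat D(\nu)+5.
\end{equation}

Consider first the effect of conditioning an SR measure on $\eta(z)=0$ for a single site $z$. The measure is multiplied by $1-(\eta(z)-u(z))/(1-u(z))$. Hence the mean at $x\ne z$ increases by $b(x):=W(x,z)/(1-u(z))\ge0$, and for $x,y\ne z$ the entry $W(x,y)$ becomes
\[
W(x,y)+\frac{m(\{x,y,z\})}{1-u(z)}+b(x)b(y)\le\Big(\sqrt{W(x,y)}+\sqrt{b(x)b(y)}\Big)^2,
\]
where we have used \eqref{three}. We apply this to the sites outside $G$ one after the other, and sum the increments by Cauchy--Schwarz. With $v:=(u^{\nu'}-u)\ind_G\ge0$, we obtain
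\[
\sqrt{W^{\nu'}(x,y)}\le\sqrt{W_G(x,y)}+\sqrt{v(x)v(y)}.
\]
Since $u^{\nu'}\le2u$, we have $v\le2\rho$. Also $\sum_xv(x)=\beta$, so $\|v\|^2\le\rho$. Consequently $\|W^{\nu'}\|\le2\|W_G\|+2\rho$. Finally, as $2\rho|V\setminus G|\le\beta$,
\[
\|f^{\nu'}\|^2\le2\|f_G\|^2+2\|v\|^2+\rho^2|V\setminus G|\le2\|f_G\|^2+3\rho.
\]
This proves \eqref{Dcond}.\qed

\subsection{The upper bound in Theorem \ref{th:network}}
We need the following estimate, which is proved in Appendix \ref{app:two}.

\begin{lemma}\label{lem:two}
Let $t:=(\lceil\gl t_*\rceil+1)/\gl$. Then $\|Q_t[\phi]\|\le C$ for all $\phi\in[-1,1]^V$ with $\bar\phi=0$.
\end{lemma}

Apply it to $\phi=\xi-\rho$. Since $\|P_t\phi\|\le1$, we get $D(\nu_t^\xi)\le C/\rho$ for every $\xi$. Then \eqref{up1} gives $d_{N,k}(t+s)\le C\rho^{-1/2}e^{-\gl s/10}$, which completes the proof of Theorem \ref{th:network}.\qed

\subsection{Proof of Theorem \ref{th:oliveira}}
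Write $d_1:=d_{N,1}$. Clearly $2d_1(t_{\mathrm{ind}})\le1/2$. Starting all the walks from $x$, we see that the Hellinger affinity $\alpha$ between $p_{t_{\mathrm{ind}}}(x,\cdot)$ and the uniform law satisfies $\alpha^k\ge3/4$. Their squared total variation distance is thus at most $1-\alpha^2\le1/k$. As $2d_1$ is submultiplicative, the time $r:=8t_{\mathrm{ind}}$ satisfies
\[
e^{-\gl r}\le2d_1(r)\le\frac4k\,2^{-6}=\frac1{16k}.
\]

Let $\nu:=\nu_{2r}^\xi$ and $\phi:=\xi-\rho$. Then $\|f\|_1\le2kd_1(r)\le1/16$, so $\beta(\nu)\le1/16$ and $\|f_G\|^2\le\rho$. By \eqref{Q1} and \eqref{Q2},
\[
W=P_r^{(2)}Q_r[\phi]+Q_r[P_r\phi],\qquad\|Q_r[\phi]\|_1\le k/2,\qquad\|Q_r[P_r\phi]\|_1\le1/2.
\]
The function $p_r(x,\cdot)+p_r(y,\cdot)$ has sum $2$, and its excess over $2/N$ has sum at most $1/(16k)$. By \eqref{Q4}, each row of $P_r^{(2)}$ is thus at most $4/N^2$ plus a nonnegative function of sum at most $1/(8k)$. Hence $W\le2k/N^2+E$, with $E\ge0$ and $\|E\|_1\le1$. Since $W_G\le4\rho^2$,
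\[
\|W_G\|\le\sqrt2\rho+\|\min(E,4\rho^2)\|\le4\rho.
\]
Now \eqref{up2} gives $d_{N,k}(2r+s)\le1/8+Ce^{-\gl s/10}$, and we conclude because $1/\gl\le r$.\qed

\section{The segment with arbitrary conductances}\label{sec:segment}

Here we prove Theorem \ref{th:segment}. By Propositions \ref{prop:lower} and \ref{prop:upper}, it remains to make $\beta$ small, which is a one-particle problem. We rescale time so that $\gl=1$, and we set
\[
t_0:=\tmix(1-\gep),\qquad\delta:=\gep/100,\qquad y:=\lfloor\delta/\rho\rfloor.
\]
Proposition \ref{prop:lower} gives
\begin{equation}\label{after}
\beta(\nu_t^\xi)+\widehat D(\nu_t^\xi)\le C/\gep\qquad\text{for all }t\ge t_0,\ \xi\in\gO_k.
\end{equation}

\subsection{Particles near the endpoints}

\begin{lemma}\label{lem:ends}
There is $C_\gep$ such that $\sum_{x\le y}P_t\xi(x)\le2\delta$ for all $\xi\in\gO_k$ and all $t\ge t_1:=t_0+C_\gep\sqrt{1+t_0}$. The same holds for the sum over $x>N-y$.
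\end{lemma}

\begin{proof}
By symmetry we treat only the left end, and we may assume $y\ge1$. Let $\nabla\phi(x):=\sqrt{c(x,x+1)}\,(\phi(x)-\phi(x+1))$ for $x<N$. Then $-\cL_1=\nabla^*\nabla$. The matrix $H:=\nabla\nabla^*$ is tridiagonal with nonpositive off-diagonal entries, and its spectrum lies in $[1,\infty)$. So $e^{-tH}$ has nonnegative entries. Since $\nabla P_t=e^{-tH}\nabla$, the function $P_t\ind_{\lint1,y\rint}$ is nonincreasing. The sum in the statement is therefore at most
\[
U(t):=\langle\ind_{\lint1,k\rint},P_t\ind_{\lint1,y\rint}\rangle.
\]
Let $a:=\min(k,y)$ and $b:=\max(k,y)$. We have $U(0)=a$ and $U(\infty)=\rho y\le\delta$, and $-U'(t)$ is proportional to $e^{-tH}(a,b)$. Thus
\begin{equation}\label{UZ}
U(t)=\rho y+(a-\rho y)\,\bP[Z>t],
\end{equation}
where $Z$ is a random variable with density proportional to $e^{-tH}(a,b)$.

\smallskip\noindent\emph{Step 1: decomposition of $Z$.}
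The argument is modelled on the classical description of passage times of birth-and-death chains (cf.\ \cite{DLP}). Let $\chi_{i,j}$ be the determinant of the principal submatrix of $\theta+H$ indexed by $\lint i,j\rint$, with value $1$ if this set is empty. If $a<b$, Cramer's rule shows that the Laplace transform of $Z$ at $\theta\ge0$ is proportional to
\[
\frac{\chi_{1,a-1}\,\chi_{b+1,N-1}}{\chi_{1,N-1}}=\frac1{\chi_{a+1,b-1}}\cdot\frac{\chi_{1,a-1}\,\chi_{a+1,N-1}}{\chi_{1,N-1}}\cdot\frac{\chi_{a+1,b-1}\,\chi_{b+1,N-1}}{\chi_{a+1,N-1}}.
\]
The last two factors are diagonal entries of resolvents of principal submatrices of $H$, and every principal submatrix has spectrum in $[1,\infty)$. Hence $Z$ has the law of an independent sum $Z_0+Z_1+Z_2$. Here $Z_0$ is a possibly empty sum of independent exponential variables, $Z_1$ and $Z_2$ are mixtures of exponential variables, and all rates are at least $1$. If $a=b$, the same holds with $Z_0=Z_2=0$.

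\smallskip\noindent\emph{Step 2: the mean of $Z_0$.}
The event that $\lint1,y\rint$ contains a particle has probability at most $\delta$ under $\mu$. Starting from $\ind_{\lint1,k\rint}$, its probability at time $t_0$ is at least $U(t_0)/a\ge\bP[Z>t_0]$. Therefore $\bP[Z_0\le t_0]\ge\bP[Z\le t_0]\ge\gep-\delta$. Let $z$ be the mean of $Z_0$. Since $\Var(Z_0)\le z$, Chebyshev's inequality gives $z\le t_0+C_\gep\sqrt{1+t_0}$.

\smallskip\noindent\emph{Step 3: decay of the tail.}
Put $v:=\sqrt{1+z}$. The function $t\mapsto\bP[Z_0>t]$ is log-concave. It is at least $3/4$ at $z-2v$ and at most $1/4$ at $z+2v$. Hence $\bP[Z_0>t+4v]\le\frac13\bP[Z_0>t]$ for all $t\ge z$. For $i=1,2$ and $t,w\ge0$, we also have $\bP[Z_i>t+w]\le e^{-w}\bP[Z_i>t]$. With $t:=\max(z,t_0)$ and $w:=4\ell v$, where $\ell$ is an integer, it follows that
\[
\bP[Z>t+3w]\le\bP[Z_0>t+w]+\sum_{i=1}^2\bP[Z_i>w,\ Z>t+w]\le(3^{-\ell}+2e^{-4\ell})\,\bP[Z>t].
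\]
By \eqref{after}, $U(t)\le2\rho y+C/\gep$. So \eqref{UZ} gives $U(t+3w)\le2\delta$ for some $\ell$ depending only on $\gep$. As $U$ is nonincreasing, the lemma follows.
\end{proof}

\subsection{Particles in the bulk}
Let $\cE(\phi):=\langle\phi,-\cL_1\phi\rangle$.

\begin{lemma}\label{lem:bulk}
For all $s\ge1$ and all $x$, we have $\|p_s(x,\cdot)-1/N\|^2\le8e^{-2s}/\min(x,N+1-x)$.
\end{lemma}

\begin{proof}
By symmetry, assume $x\le n:=\lceil N/2\rceil$. A function $\phi$ supported on at most $N/2$ sites satisfies $\|\phi\|^2\le2\|\phi-\bar\phi\|^2\le2\cE(\phi)$. Treating the two sides of $n$ separately, we get $\|\phi\|^2\le2\cE(\phi)$ whenever $\phi(n)=0$.

Let $g$ have mean zero. Taking $\phi=g(\max(\cdot,x))-g(n)$ and then $\phi=g-g(n)$, we find
\[
x\,(g(x)-g(n))^2\le2\cE(g),\qquad Ng(n)^2\le2\cE(g).
\]
Thus $g(x)^2\le8\cE(g)/x$. For $s\ge1$ and $\psi$ of mean zero, the spectral theorem gives $\cE(P_s\psi)\le e^{-2s}\|\psi\|^2$. We take $g=P_s\psi$ and maximize over $\|\psi\|=1$.
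\end{proof}

\subsection{Proof of Theorem \ref{th:segment}}
Let $f$ and $G$ refer to $\nu^\xi_{t_1}$, and let $I:=\lint y+1,N-y\rint$. Write
\[
f=f_G+f\ind_{I\setminus G}+f\ind_{V\setminus(I\cup G)}.
\]
By \eqref{after}, the first term has squared norm at most $C\rho/\gep$, and the second has $\ell^1$ norm at most $C/\gep$. By Lemma \ref{lem:ends}, the third has $\ell^1$ norm at most $4\delta$. We center each term and apply $P_s$ with $s\ge1$. For the second term we use Lemma \ref{lem:bulk}, noting that $\min(x,N+1-x)\ge\delta/\rho$ on $I$. This gives $P_sf=f'+f''$ with $\|f'\|^2\le C_\gep\rho e^{-2s}$ and $\|f''\|_1\le8\delta$. Consequently
\[
\beta(\nu^\xi_{t_1+s})\le4\sum_x\big(P_sf(x)-\rho/2\big)_+\le4\|f''\|_1+\frac{2\|f'\|^2}\rho\le32\delta+C_\gep e^{-2s}.
\]
By \eqref{up2} and \eqref{after}, $d_{N,k}(t_1+2s)\le64\delta+C_\gep e^{-s/10}$. This is at most $\gep$ for some $s$ depending only on $\gep$.\qed

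\section{The cutoff profile}\label{sec:profile}

\subsection{Proof of Theorem \ref{th:profile}}
We again rescale time so that $\gl=1$. In this subsection constants may depend on $K$. For $\xi\in\gO_k$, write $f_t:=P_t\xi-\rho$. The largest entry of $p_t$ lies on the diagonal and is nonincreasing in $t$. So $p_t\le K/N$ for $t\ge1$, and $\|f_1\|^2\le K\rho k$. Using also $\|p_{1/2}(x,\cdot)\|^2\le K/N$, we get
\begin{equation}\label{ft}
\|f_t\|^2\le C\rho ke^{-2t}\quad(t\ge1),\qquad\|f_t\|_\infty\le C\rho e^{-t}\quad(t\ge2).
\end{equation}
This is the upper bound on $\Delta$. A unit eigenfunction $g$ for the gap satisfies $g=e^{1/2}P_{1/2}g$, so $\|g\|_\infty\le\sqrt{eK/N}$ and $\|g\|_1\ge\sqrt{N/(eK)}$. The lower bound on $\Delta$ then follows from \eqref{hull} and \eqref{sign}.

Both $d_{N,k}$ and $\Delta$ are nonincreasing. In view of the bounds on $\Delta$, and passing to subsequences, it suffices to prove the following: if $\xi=\xi_N$ and $t=t_N\ge\frac12\log k-O(1)$ satisfy $\|f_t\|/\sigma\to\alpha\in[0,\infty)$, then
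\begin{equation}\label{goal}
\|\nu_t^\xi-\mu\|_{\TV}\to\erf(\alpha/\sqrt8).
\end{equation}
Constants may now depend on the $O(1)$ term as well, but not on the parameter $s$ below. Let $h_j$ be the components of $d\nu_t^\xi/d\mu$.

\smallskip\noindent\emph{Step 1: high degrees.}
Fix $s\ge0$. By \eqref{Q2} and \eqref{ft},
\begin{equation}\label{Qsmall}
\|f_{t-s}\|^2\le C\rho e^{2s},\qquad\sup_{r\ge0}\|Q_r[f_{t-s}]\|=o(\rho).
\end{equation}
By \eqref{Q1}, the two-point function at time $t-s$ is $P_1^{(2)}Q_{t-s-1}[f_0]+Q_1[f_{t-s-1}]$. By \eqref{Q2} and \eqref{Q4}, the first term is at most $2K^2k/N^2$ everywhere. Hence, for large $N$,
\begin{equation}\label{Wbd}
\big\|W^{\nu^\xi_{t-s}}\big\|\le3K^2\rho.
\end{equation}
We apply \eqref{hj} to $\nu^\xi_{t-s}$, with $w=3K^2\rho$ and one sufficiently large $s$. For large $N$, this gives
\begin{equation}\label{tail}
\mu[h_j^2]\le C2^{-j}\qquad\text{for all }j.
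\end{equation}

\smallskip\noindent\emph{Step 2: fixed degree.}
We claim that, for each fixed $j$,
\begin{equation}\label{fixed}
\big\|\pi_j\big(M_j^{\nu_t^\xi}-f_t^{[j]}\big)\big\|=o(\rho^{j/2}).
\end{equation}
This is trivial for $j=1$, so let $j\ge2$. For $T\in(0,1)$, the spectral theorem and Jensen's inequality give $p_T(x,x)\le(K/N)^T$. Taking $T$ small in \eqref{gapT}, we get $\gamma_j\ge j-1$ for large $N$. At time $t-s$, the bounds \eqref{M1}, \eqref{Qsmall} and \eqref{Wbd} show that $\|M_j-f_{t-s}^{[j]}\|\le C_j\rho^{j/2}e^{(j-2)s}$. By \eqref{dual},
\[
\big\|\pi_j\big(M_j^{\nu^\xi_t}-P_s^{(j)}f_{t-s}^{[j]}\big)\big\|\le C_j\rho^{j/2}e^{-s}.
\]
Let $\nu'$ be the product measure with means $P_{t-s}\xi$. Then $P_s^{(j)}f_{t-s}^{[j]}=M_j^{\nu'_s}$. The measure $\nu'_s$ is SR, with means $\rho+f_t$ and two-point function $Q_s[f_{t-s}]$. By \eqref{M1} and \eqref{Qsmall}, $\|M_j^{\nu'_s}-f_t^{[j]}\|=o(\rho^{j/2})$. Since $s$ is arbitrary, \eqref{fixed} follows.

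\smallskip\noindent\emph{Step 3: removing the projection.}
Let $a:=f_t^{[j]}-\pi_jf_t^{[j]}$. As $f_t$ has sum zero, $\partial f_t^{[j]}(A)=-f_t^{[j-1]}(A)\sum_{x\in A}f_t(x)$. Hence
\[
\|a\|^2\le\frac{\|\partial f_t^{[j]}\|^2}{N-2j+2}\le\frac{C_j\rho^j}N.
\]
Under the product Bernoulli measure of density $\rho$, the function $F_a$ has second moment $\sigma^{2j}\|a\|^2$. The density of $\mu$ with respect to that measure is at most $C\sqrt k$. Since $\kappa_j\sim\sigma^{2j}$, we get $\mu[(\kappa_j^{-1}F_a)^2]\le C_j\sqrt k/N\to0$. Combining this with \eqref{decomp} and \eqref{fixed}, we obtain in $L^2(\mu)$
\begin{equation}\label{ej}
h_j=e_j(Y)+o(1),\qquad Y_x:=\sigma^{-2}f_t(x)(\eta(x)-\rho),
\end{equation}
where $e_j$ is the elementary symmetric polynomial of degree $j$.

\smallskip\noindent\emph{Step 4: the limit.}
By \eqref{ft}, $\max_x|Y_x|\le\sigma^{-2}\|f_t\|_\infty\le C/\sqrt k$. Under $\mu$, the sum $\sum_xY_x$ is centered and its variance tends to $\alpha^2$. A sum sampled without replacement is asymptotically normal when its possible terms are uniformly negligible compared with its standard deviation \cite{Haj}. Thus $\sum_xY_x$ converges in law to $\alpha\mathcal N$, with $\mathcal N$ a standard Gaussian variable.

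The sum $\sum_xY_x^2$ is affine in $\eta$. Its mean is $\|f_t\|^2/\sigma^2$, and its variance is $O(1/k)$ by \eqref{ES}. So it tends to $\alpha^2$ in probability, and all higher power sums tend to $0$. By Newton's identities, the variables $e_j(Y)$ converge jointly in law to the Taylor coefficients of $z\mapsto\exp(z\alpha\mathcal N-z^2\alpha^2/2)$. With \eqref{tail} and \eqref{ej}, this shows that $d\nu_t^\xi/d\mu$ is bounded in $L^2(\mu)$ and converges in law to $e^{\alpha\mathcal N-\alpha^2/2}$. Therefore
\[
\|\nu_t^\xi-\mu\|_{\TV}\to\tfrac12\mathbf E\big|e^{\alpha\mathcal N-\alpha^2/2}-1\big|=\erf(\alpha/\sqrt8),
\]
which is \eqref{goal}.\qed

\subsection{Proof of Theorem \ref{th:LLN}}
Let $R$ be the matrix of effective resistances and let $R_{\max}$ be its largest entry. For $g$ of mean zero, we have $\|g\|_\infty^2\le R_{\max}\cE(g)$ and $\cE(P_{t/2}g)\le\|g\|^2/t$. As in Lemma \ref{lem:bulk}, we deduce
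\begin{equation}\label{res}
p_t(x,x)-1/N=\|p_{t/2}(x,\cdot)-1/N\|^2\le R_{\max}/t.
\end{equation}

We next find the bottom of the spectrum. On the segment this was done in \cite{YangSpec}; the following argument covers both graphs. Let $\Pi$ be the projection onto functions of mean zero. The inverse of $-\cL_1$ on these functions is $\mathsf G=-\frac12\Pi R\Pi$. We mark with a subscript $0$ the objects associated with unit conductances. By \eqref{LLN}, the entries of $R-R_0$, and hence those of $\mathsf G-\mathsf G_0$, are uniformly $o(N)$. In particular $N^{-2}(\mathsf G-\mathsf G_0)\to0$ in operator norm. This gives $\gl\sim\gl_0$, which is the stated asymptotics of $\gl$. Then \eqref{res} implies \eqref{U}.

The unit eigenfunctions associated with $\gl_0$ are $\pm\sqrt{2/N}\cos(\pi(x-1/2)/N)$ on the segment and $\sqrt{2/N}\cos(2\pi x/N+\theta)$ on the circle. The next eigenvalue is asymptotic to $4\gl_0$. So every unit eigenfunction $g$ of $-\cL_1$ with eigenvalue $\gl'\in(0,2\gl]$ satisfies $\gl'\sim\gl_0$ and $\|g-g_0\|\to0$ for one of these functions $g_0$. The identity $g-g_0=\gl'\mathsf Gg-\gl_0\mathsf G_0g_0$ improves this to $\|g-g_0\|_\infty=o(N^{-1/2})$.

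Let $E$ be the span of these eigenfunctions, which has dimension at most $2$. Summing the $k$ largest values of the cosine, we get, uniformly over unit vectors $g\in E$,
\[
\max_{\xi\in\gO_k}\langle\xi,g\rangle=(1+o(1))\frac{\sqrt{2N}}\pi\sin(\pi\rho).
\]
Let $t=\gl^{-1}(\frac12\log k+s)$. The component of $f_t$ orthogonal to $E$ has norm at most $e^{-2(\gl t-1)}\|f_{1/\gl}\|=o(\sigma)$. On $E$, the operator $P_t$ has norm $e^{-\gl t}$, attained at an eigenfunction. Therefore
\[
\Delta(t)=\frac{e^{-\gl t}}{\sigma}\,\frac{\sqrt{2N}}\pi\sin(\pi\rho)+o(1)=\frac{\sqrt2\sin(\pi\rho)}{\pi\rho\sqrt{1-\rho}}\,e^{-s}+o(1),
\]
and \eqref{profileLLN} follows from Theorem \ref{th:profile}.\qed

\begin{rem}
For IID conductances on the segment and $k\to\infty$, the convergence in Theorem \ref{th:profile} holds in probability without any moment assumption. Indeed, fix a small $\delta>0$ and let $a:=\lceil\delta N\rceil$. By exchangeability and Markov's inequality, $R(a,N+1-a)\ge R_{\max}/2$ with probability at least $1-8\delta$. On this event, the test function $R(1,\cdot)$ gives $\gl NR_{\max}\le4/\delta^2$. By \eqref{res}, the condition \eqref{U} then holds with $K=1+4/\delta^2$.
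\end{rem}

\appendix

\section{Upper bound on the two-point function}\label{app:two}

We prove Lemma \ref{lem:two}. Rescale time so that $\gl=1$, and set
\[
n:=\lceil t_*\rceil\ge1,\qquad\phi_s:=P_s\phi,\qquad\Lambda:=\max\Big(1,\frac{\log N}{2n}\Big).
\]
The function $s\mapsto\|\phi_s\|^2$ is log-convex. It is bounded by $Ne^{-2s}$, and it is at most $1$ at $s=n$. Hence
\begin{equation}\label{interp}
\|\phi_s\|^2\le Ne^{-2\Lambda s},\qquad\|\phi_{n-s}\|^2\le e^{2\Lambda s}\qquad\text{for }0\le s\le n.
\end{equation}
By \eqref{Q1},
\begin{equation}\label{sumQ}
Q_{n+1}[\phi]=\sum_{s=0}^nP_s^{(2)}Q_1[\phi_{n-s}].
\end{equation}
By \cite{CLR}, $P_s^{(2)}$ contracts functions of mean zero by $e^{-s}$. Separating the constant part and using \eqref{Q2}, we get for every $\psi\in\bbR^V$ and $0\le r\le s$
\begin{equation}\label{gain}
\|P_s^{(2)}Q_1[\psi]\|\le\|\psi\|^2/N+e^{-(s-r)}\|P_r^{(2)}Q_1[\psi]\|.
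\end{equation}
We bound the terms of \eqref{sumQ} in two ranges.

\smallskip\noindent\emph{The case $s\ge n/2$.}
Let $X:=Q_1[\phi_{n-s}]$, whose row sums are at most $1$ by \eqref{Q2}. By \eqref{Q4}, $P_n^{(2)}(A,B)\le\sum_{x\in A,\,y\in B}p_n(x,y)^2$ for $A,B\in\gO_2$. Therefore
\[
\|P_{n/2}^{(2)}X\|^2=\langle X,P_n^{(2)}X\rangle\le\sum_{x,y}p_n(x,y)^2\le2.
\]
The last inequality holds because $\sum_{x,y}p_n(x,y)^2-1$ is the average of $\|P_n\psi-\bar\psi\|^2$ over $\psi\in\{-1,1\}^V$, and $n\ge t_*$. By \eqref{gain},
\begin{equation}\label{early}
\|P_s^{(2)}Q_1[\phi_{n-s}]\|\le e^{-2(n-s)}+\sqrt2\,e^{-(s-n/2)}.
\end{equation}

\smallskip\noindent\emph{The case $s<n/2$.}
We split $\phi_{n-s}$ according to its size. Let $\psi:=\phi_{n-s}\ind_{\{\theta<|\phi_{n-s}|\le\Theta\}}$, where $0<\theta\le\Theta$. Let $b\in[0,s]$ and $r:=(s+b)/2$. The function $\chi:=(|\phi_b|-\theta/2)_+$ takes values in $[0,1]$ and is at most $\phi_b^2/(2\theta)$. By Jensen's inequality,
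\[
|\psi|\le2(|\phi_{n-s}|-\theta/2)_+\le2P_{n-s-b}\chi.
\]
Using \eqref{interp} to bound $\bar\chi$, we deduce
\[
v:=P_{2r+1}|\psi|\le2P_{n+1}\chi\le\theta^{-1}e^{-2\Lambda b}+2\zeta,
\]
where $\zeta:=P_{n+1}\chi-\bar\chi$ satisfies $\|\zeta\|\le1$ by the definition of $t_*$. Now \eqref{Q3}, \eqref{Q2} and \eqref{interp} give
\begin{equation}\label{level}
\|P_r^{(2)}Q_1[\psi]\|^2\le2\langle Q_1[\psi],v^{[2]}\rangle\le\langle P_1(\psi^2),v^2\rangle\le2\theta^{-2}e^{2\Lambda s-4\Lambda b}+8\Theta^2.
\end{equation}

Put $\theta_1:=e^{-\Lambda s/2}$ and $\theta_2:=e^{-\Lambda s+s/2}\le\theta_1$. Write $\phi_{n-s}=\psi_1+\psi_2+\psi_3$, according to whether $|\phi_{n-s}|$ lies in $(\theta_1,1]$, in $(\theta_2,\theta_1]$ or in $[0,\theta_2]$. We apply \eqref{level} to $\psi_1$ with $b=3s/4$ and to $\psi_2$ with $b=s$, and we apply \eqref{Q2} and \eqref{interp} to $\psi_3$. The results are
\[
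\|P^{(2)}_{7s/8}Q_1[\psi_1]\|^2\le10,\qquad\|P_s^{(2)}Q_1[\psi_2]\|^2\le10e^{-s},\qquad\|Q_1[\psi_3]\|^2\le e^s.
\]
Each entry of $Q_1$ is a nonnegative quadratic form, so $0\le Q_1[\phi_{n-s}]\le3\sum_iQ_1[\psi_i]$. By \eqref{gain},
\begin{equation}\label{late}
\|P_s^{(2)}Q_1[\phi_{n-s}]\|\le3e^{-2(n-s)}+Ce^{-s/8}.
\end{equation}
Summing \eqref{early} and \eqref{late} in \eqref{sumQ} proves the lemma.\qed

\section{Proof of Lemma \ref{lem:gap}}\label{app:gap}

We reproduce the argument of \cite{HKS,Alon} in our notation. Fix $a\in\cH_j$ with $\|a\|=1$. For a symmetric matrix $w$, let
\[
\cE_w:=\frac12\sum_{x,y}w(x,y)J(x,y),\qquad J(x,y):=\sum_{A\in\gO_{j-1}:\ x,y\notin A}\big(a(A\cup\{x\})-a(A\cup\{y\})\big)^2,
\]
so that $\cE_c=\langle a,-\cL_ja\rangle$. The octopus inequality \cite[Theorem 2.3]{CLR}, projected onto $\gO_j$, gives for every site $z$ and every probability vector $q$ on $V$
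\[
\sum_{x,y}q(x)q(y)J(x,y)\le2\sum_xq(x)J(z,x).
\]
Taking $q=p_t(z,\cdot)$ and summing over $z$, we get $\cE_{p_{2t}}\le2\cE_{p_t}$. Hence $\cE_{p_T}\le\lim_{\ell\to\infty}2^\ell\cE_{p_{T/2^\ell}}=T\cE_c$.

For $A\in\gO_{j-1}$, let $a_A(x):=a(A\cup\{x\})$ if $x\notin A$, and $a_A(x):=0$ otherwise. Each $a_A$ has mean zero, and $\sum_A\|a_A\|^2=j$. Therefore
\[
j(1-e^{-\gl T})\le\frac12\sum_A\sum_{x,y}p_T(x,y)\big(a_A(x)-a_A(y)\big)^2=\cE_{p_T}+\sum_{S\in\gO_j}a(S)^2\sum_{x,y\in S,\ x\ne y}p_T(x,y),
\]
which proves \eqref{gapT}. Finally, $\langle\ind_S,P_T\ind_S\rangle\le j^2/N+je^{-\gl T}$ and $j\le N/2$. The choice $T=2/\gl$ gives $\gamma_j\ge\frac12(\frac12-2e^{-2})j\gl\ge j\gl/10$.\qed

\end{document}
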